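\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
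\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Fluctuations of the supersymmetric hyperbolic sigma model in the whole delocalized phase and in the two-dimensional subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $H^{2|2}$ sigma model is a model of the Anderson transition, and its field $u$ is the random environment of the vertex-reinforced jump process. For $d\ge3$ and large inverse temperature $W$, Disertori, Spencer and Zirnbauer showed that $u$ has bounded fluctuations.

We identify the scaling limit. For $d\geq3$ and every $W$ in the delocalized phase, the two bosonic fields converge to independent Gaussian free fields with the same stiffness. The convergence holds jointly for a class of observables $F(e^u)$, and we obtain the exact asymptotics of the two-point function. For $d=2$, in a box of size $N$ with $\log N/(2\pi W)\to t$, we prove the free field limit for all $t\in(0,1)$, with stiffness $(1-t)W$. In this regime $e^{u_0}$ is asymptotically log-normal, while it tends to zero if $t\ge1$.

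The proof carries the martingale and homogenization method for the KPZ equation in \cite{NN23} over to a model that has no time direction.
\end{abstract}

\noindent\textbf{Keywords}: $H^{2|2}$ model, Vertex-reinforced jump process, Gaussian free field, Local limit theorem, Homogenization.\\
\textbf{AMS 2020 subject classifications}: Primary 60K35. Secondary 60K37, 60F05, 82B44.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main results}

In horospherical coordinates, Zirnbauer's $H^{2|2}$ model \cite{Z91} on a finite set $\Lambda\subset\Z^d$ is the probability measure
\begin{equation}\label{eq:model}
\exp\Big(-W\sum_{\{x,y\}}\Big[\cosh(u_x-u_y)-1+\tfrac12e^{u_x+u_y}(s_x-s_y)^2\Big]\Big)
\det\mathcal L^u_\Lambda\prod_{x\in\Lambda}\frac{e^{-u_x}\dd u_x\dd s_x}{2\pi}.
\end{equation}
Here $W>0$, the sum runs over nearest-neighbour edges, $u=s=0$ outside $\Lambda$, and $\mathcal L^u_\Lambda$ is the positive Dirichlet Laplacian with conductances $We^{u_x+u_y}$. Sabot and Tarr\`es \cite{ST15} showed that $u$ is the random environment of the vertex-reinforced jump process (VRJP). See \cite{BH22} for a survey.

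The following is known from \cite{DS10,DSZ10,ST15,SZ19,P24}.

\begin{theorem}\label{thm:known}
The fields $e^u$ can be coupled so that they converge almost surely, as $\Lambda\uparrow\Z^d$, to a stationary ergodic field $\psi$. Either $\psi\equiv0$ a.s.\ and the VRJP is recurrent, or $\psi>0$ everywhere a.s.\ and the VRJP is transient. For $d\ge3$ there is $W_c\in(0,\infty)$ such that the first case holds for $W<W_c$ and the second for $W>W_c$.
\end{theorem}

The second case is the delocalized phase. The spin-wave picture predicts that in this phase $u$ and $s$ become free fields at large scales. The action in \eqref{eq:model} is nonlocal and is not convex, so the theory of convex gradient models \cite{NS97} does not apply. To our knowledge, the prediction has not been proved for any $W$.

For $d=2$ the field $\psi$ always vanishes \cite{S21,KP21}, and we let $W$ grow with the volume. Write $|x|$ for the maximum norm, $B_r(x)=\{y\in\Z^d:|y-x|<r\}$ and $B_r=B_r(0)$. We consider two regimes, with $N\to\infty$.
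\begin{itemize}
\item[(I)] $d\ge3$, and $W$ is fixed with $\psi>0$ a.s. We put $D=\R^d$, $\Lambda=\Z^d$ and $u=\log\psi$. Given $u$, the field $s$ is centered Gaussian, and its covariance is the Green function of the conductances $We^{u_x+u_y}$.
\item[(II)] $d=2$, $D=(-1,1)^2$, $\Lambda=B_N$, and $W=W_N$ satisfies $\frac{\log N}{2\pi W}\to t\in(0,1)$. The pair $(u,s)$ has law \eqref{eq:model}, and we put $\psi=e^u$.
\end{itemize}
Our first theorem explains the restriction $t<1$.

\begin{theorem}\label{thm:onepoint}
Let $d=2$, $\Lambda=B_N$ and $\frac{\log N}{2\pi W}\to t\in(0,\infty)$. Then
\[
e^{u_0}\Rightarrow
\begin{cases}
Z_t:=\exp\big(\sigma_t\mathcal N-\tfrac12\sigma_t^2\big),&t<1,\\
0,&t\ge1,
\end{cases}
\qquad \sigma_t^2=\log\frac1{1-t},
\]
where $\mathcal N$ is standard normal. For $t<1$, the moments of all real orders converge.
\end{theorem}

Let $\mathfrak F$ be the set of $F\in C^2((0,\infty))$ such that $|F''(z)|\le C(z^p+z^{-p})$ for some $C,p$. For $F\in\mathfrak F$ and $f\in C_c^\infty(D)$, put $f_N(x)=f(x/N)$, $\alpha_N=\sqrt W\,N^{-(d+2)/2}$, and
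\[
\cX_N(F,f)=\alpha_N\sum_xf_N(x)\big(F(\psi(x))-\E F(\psi(x))\big),\qquad
\cS_N(f)=\alpha_N\sum_xf_N(x)s_x .
\]
In regime (II), set $Z=Z_t$ and $a=1-t$. In regime (I), set $Z=\psi(0)$ and
\begin{equation}\label{eq:defa}
a=\inf_\chi\ \E\sum_{i=1}^d\psi(0)\psi(e_i)\big(\delta_{i1}+\chi(e_i)-\chi(0)\big)^2,
\end{equation}
where $\chi$ ranges over bounded stationary functions of the environment. We will see that $0<a<\infty$ and that $Z$ has moments of all real orders. Let $\cG$ be the Green function of $-\Delta$ on $D$, with Dirichlet boundary condition if $d=2$.

\begin{theorem}\label{thm:main}
In both regimes, jointly for finitely many $F\in\mathfrak F$ and $f\in C_c^\infty(D)$,
\[
\cX_N(F,f)\Rightarrow \frac{I_F}{\sqrt a}\,\Phi(f),\qquad
\cS_N(f)\Rightarrow\frac1{\sqrt a}\,\Phi'(f),\qquad I_F:=\E[ZF'(Z)].
\]
Here $\Phi$ and $\Phi'$ are independent Gaussian free fields on $D$, that is, centered Gaussian fields with covariance $\cG$.
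\end{theorem}

\begin{example}
For $F=\log$ we have $I_F=1$. Thus $u$ and $s$ have the same stiffness $aW$. In regime (II) this stiffness equals $W-\frac1{2\pi}\log N+o(W)$, which is the logarithmic weak localization correction predicted by scaling theory \cite{AALR79}. For $F(z)=z^p$ in regime (II), we have $I_F=p(1-t)^{-p(p-1)/2}$.
\end{example}

The transverse component of the spin is $y_x=e^{u_x}s_x$.

\begin{theorem}\label{thm:twopoint}
In regime (I), as $|x|\to\infty$,
\[
\E[y_0y_x]=\mathrm{Cov}(\psi(0),\psi(x))=\frac{1+o(1)}{aW}\,\cG(0,x).
\]
\end{theorem}

\begin{cor}\label{cor:vrjp}
In regime (I), let $u^0$ be the environment of the VRJP started at the origin, so that its jump rates after the usual time change are $\frac12We^{u^0_y-u^0_x}$. If $f\in C_c^\infty(\R^d)$ and $\int f=0$, then $\alpha_N\sum_xf_N(x)u^0_x\Rightarrow a^{-1/2}\Phi(f)$.
\end{cor}

We study $e^u$ through its representation as a partition function \cite{STZ17,SZ19}. There is a positive random potential $(\beta_x)_{x\in\Z^d}$, invariant in law under lattice symmetries, whose restrictions to two sets at graph distance at least $2$ are independent. Let $H=2\beta-\sW$, where $\sW$ is $W$ times the adjacency matrix. For finite $\Lambda$, let $G^\Lambda=(H_{\Lambda\Lambda})^{-1}$, extended by zero. Let $\psi^\Lambda$ solve $H\psi^\Lambda=0$ in $\Lambda$, with $\psi^\Lambda=1$ outside. Then $\psi^\Lambda$ has the law of $e^u$ under \eqref{eq:model}, and
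\[
\psi^\Lambda(x)=\sum_{x=x_0,\dots,x_n}\ \prod_{i<n}\frac W{2\beta_{x_i}},
\]
where the sum is over nearest-neighbour paths stopped on leaving $\Lambda$. This is the coupling in Theorem \ref{thm:known}. In regime (I) we write $\psi^{\Z^d}=\psi$ and $G^{\Z^d}=\lim_\Lambda G^\Lambda$. This limit is increasing and finite, and $H\psi=0$.

\begin{rem}
The closest earlier results are as follows. For $d\ge3$ and large $W$, the paper \cite{DSZ10} proves moment bounds and quasi-diffusive estimates, \cite{SZ19} proves a functional central limit theorem for the walk, and \cite{G20} studies the quenched Green function. For general $W$ in the delocalized phase, $\psi^\Lambda(0)$ is uniformly integrable \cite{R22}. Its moments are bounded for $d\ge4$ above a slab threshold \cite{BLPS25}, a paper that also develops the analogy with polymers. For $d=2$, the papers \cite{S21,KP21} give polynomial upper bounds on fractional moments. None of these results identifies a limit law for the field.
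\end{rem}

\begin{rem}
Our plan comes from Nakajima and Nakashima \cite{NN23}, who treat functions of the solution of the stochastic heat equation; see also \cite{CNN22,CSZ20}. One expands $F$ along a martingale. The early part and the It\^o correction do not fluctuate. In the bracket of the remaining martingale, one factorizes the point-to-point partition function and replaces the local factors by their means. This produces $I_F$. In the present setting, the size of the revealed region plays the role of time.

Two difficulties are specific to the sigma model. There is no explicit second moment, and we get moment bounds from a renewal property of the VRJP, in the spirit of \cite{J22}. Also, the stiffness is renormalized, and in $d=2$ it has to be computed together with the moments. The resulting law $Z_t$ is the one found for directed polymers in \cite{CSZ17}. We do not treat the critical window around $t=1$, or the edge-reinforced walk.
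\end{rem}

\noindent\textbf{Note:} Constants $C$ may change from line to line. We write $\|\cdot\|_p$ for the norm of $L^p(\IP)$. A field is \emph{bounded in $L^p$} if the bound is uniform in the site and along the sequence considered. We use
\[
\nabla_iv(x)=v(x+e_i)-v(x),\quad \nabla_i^*v(x)=v(x-e_i)-v(x),\quad \nabla^*\theta=\sum_i\nabla_i^*\theta_i,
\]
and $\Delta=-\nabla^*\nabla$ on lattice functions. Finally, $\cF_U=\sigma(\beta_x:x\in U)$ and $\psi_r(x)=\psi^{B_r(x)}(x)$. The field $\psi_r$ is stationary, with range of dependence $O(r)$ for $r\geq 1$.

\medskip
\noindent\textbf{Organization of the article.} Section \ref{sec:est} contains the moment bounds, the homogenization result and the local limit theorem, and proves Theorem \ref{thm:twopoint}. Section \ref{sec:2d} treats dimension two and proves Theorem \ref{thm:onepoint}. Section \ref{sec:main} proves Theorem \ref{thm:main} and Corollary \ref{cor:vrjp}.

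\section{Estimates for the Partition Functions}\label{sec:est}

\subsection{Martingale property}

We need the model on general finite graphs. Let $\Lambda$ be a finite set, $\sW$ a symmetric matrix with nonnegative entries, and $h\in[0,\infty)^\Lambda$. We regard $h_x$ as the weight of an edge from $x$ to a root $\partial$, and assume that every vertex is connected to the root. With $H=2\beta-\sW$, let
\[
\nu^{\sW,h}(\dd\beta)=\Big(\frac2\pi\Big)^{|\Lambda|/2}\mathbf 1_{H>0}\,
e^{-\frac12\la1,H1\ra-\frac12\la h,H^{-1}h\ra+\la h,1\ra}\frac{\dd\beta}{\sqrt{\det H}} .
\]
Put $G=H^{-1}$, $\psi=Gh$ and $\psi(\partial)=1$. The model on $\Lambda\subset\Z^d$ is obtained by taking $\Lambda^c$ as the root. We use three known facts.
\begin{itemize}
\item[(F1)] (\cite[Lemma 5]{SZ19}, \cite{LW20}.) The measure $\nu^{\sW,h}$ is a probability. If $\Lambda=U\sqcup S$, then $\beta_U$ has law $\nu^{\sW_{UU},\,h_U+\sW_{US}1}$. Given $\beta_U$, the law of $\beta_S$ is $\nu^{\check\sW,\check h}$, where $G^U=(H_{UU})^{-1}$ and
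\[
\check\sW=\sW_{SS}+\sW_{SU}G^U\sW_{US},\qquad \check h=h_S+\sW_{SU}G^Uh_U.
\]
\item[(F2)] (\cite{ST15}, \cite[Theorem 3]{STZ17}.) The VRJP jumps from $x$ to $y$ at rate $\sW_{xy}L_y$, where $L_y$ is one plus the time spent at $y$. Start it at the root, and change time so that the time spent at $y$ becomes $L_y^2-1$. The result is a mixture of Markov jump processes with rates $\frac12\sW_{xy}\psi(y)/\psi(x)$.
\item[(F3)] (\cite[Theorems 6 and 7]{P24}.) Let $v\ge0$ be a vector and $\phi$ a convex function. Then $\E\phi(\la v,\psi\ra)$ does not increase when edge weights are increased, or when vertices of $\Lambda$ are identified. In the latter case the corresponding weights and entries of $v$ are added.
\end{itemize}

Take $S=\{x\}$ in (F1), and write $\eta=\check h$. This is the sum, over paths from $x$ to the root that do not return to $x$, of the product of the edge weights divided by the product of $2\beta$ over the interior vertices. We have $G(x,x)=\psi(x)/\eta$. Given the potential off $x$, the variable $\psi=\psi(x)$ has the inverse Gaussian density $\sqrt{\eta/(2\pi z^3)}\,e^{-\eta(z-1)^2/(2z)}$. Under this law, $\eta(\psi-1)^2/\psi$ is distributed as $\mathcal N^2$, and
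\begin{equation}\label{eq:IG}
\E[\psi\,\phi(\psi)\mid\eta]=\E[\phi(1/\psi)\mid\eta],\qquad
\E\big[e^{-\eta\psi(z^2-1)/2}\mid\eta\big]=e^{-\eta(z-1)}\quad(z\ge1).
\end{equation}
Since $1/\psi\le2+(\psi-1)^2/\psi$, it follows that
\begin{equation}\label{eq:mom}
\E\psi(x)^{p+1}=\E\psi(x)^{-p}\le C_p(1+\E\eta^{-p}),\qquad p>0.
\end{equation}
On $\Z^d$ we have $2\beta_x/W=2d/\psi_1(x)$, and $\psi_1(x)$ is inverse Gaussian with $\eta=2dW$. Keeping a single path in $\eta$, we get for finite $\Lambda\subset\Z^d$ and $W\ge W_0>0$ that
\begin{equation}\label{eq:crude}
\E\eta^{-p}\le C(p,\Lambda,W_0)\,W^{-p}.
\end{equation}
In particular, $\psi^\Lambda$ and $G^\Lambda$ have all moments.

Define polynomials $P_k$ by $e^{\lambda X-\lambda^2V/2}=\sum_k\lambda^kP_k(X,V)/k!$. The next lemma is a form of the exponential martingale of \cite{DMR17,SZ19}.

\begin{lemma}\label{lem:mart}
Let $U\subset\Lambda\subset\Z^d$ be finite, and let $v\in\R^\Lambda$ be $\cF_U$-measurable with all moments. Put
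\[
X=\la v,\psi^\Lambda-\psi^U\ra,\qquad V=\la v,(G^\Lambda-G^U)v\ra.
\]
Then $0\le V\le\la v,G^\Lambda v\ra$, and $\E[P_k(X,V)\mid\cF_U]=0$ for all $k\ge1$. In particular,
\begin{equation}\label{eq:BDG}
\E[X\mid\cF_U]=0,\qquad \E X^2=\E V,\qquad \|X\|_{2k}^2\le C_k\|V\|_k .
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\cF_U$. Let $S=\Lambda\setminus U$ and $b=v_S+\sW_{SU}G^Uv_U$. By Schur's formula,
\[
G^\Lambda_{SS}=(2\beta_S-\check\sW)^{-1},\quad \psi^\Lambda_S=G^\Lambda_{SS}\check h,\quad
X=\la b,\psi^\Lambda_S-1\ra,\quad V=\la b,G^\Lambda_{SS}b\ra.
\]
This gives $V\geq0$, and the upper bound on $V$ holds because $G^U$ is positive semidefinite. If $v\ge0$ and $\lambda\ge0$, then $e^{-\lambda X-\lambda^2V/2}$ is the density of $\nu^{\check\sW,\check h+\lambda b}$ with respect to $\nu^{\check\sW,\check h}$. Its conditional mean is therefore one. We may differentiate at $\lambda=0+$, since $X$ is bounded below and all moments are finite. The identities obtained are polynomial in $v$, so they hold for all real $v$. Finally, $\E P_{2k}(X,V)=0$ and H\"older's inequality give
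\[
\|X\|_{2k}^{2k}\le C_k\sum_{j=1}^k\|X\|_{2k}^{2k-2j}\|V\|_k^j,
\]
which implies the last bound.
\end{proof}

By Jensen's inequality, a bound on $\E\psi^\Lambda(x)^p$ with $p\notin(0,1)$ passes to all subsets of $\Lambda$. We use this without further comment.

\subsection{$L^p$-bounds}

The following lemma reduces moment bounds to an estimate at a single level.

\begin{lemma}\label{lem:tail}
There is a universal constant $C_0$ with the following property. On any finite rooted graph, if $b\ge1$, $p>0$ and
\[
C_0\,\E(\psi(x)-b)_+\le(3b)^{-p-1},
\]
then $\E\eta^{-p}\le C(b,p)$.
\end{lemma}

\begin{proof}
Start the VRJP at $x$, and let $\ell$ be the value of $L_x$ when it first hits $\partial$. We claim that
\begin{equation}\label{eq:localtime}
\IP(\ell>z)=\E e^{-\eta(z-1)},\qquad z\ge1.
\end{equation}
Apply (F2) with $x$ as the root, and call the corresponding field $\tilde\psi$. By (F1), the law of the potential off $\{x,\partial\}$ does not depend on which of these two vertices is the root. Given this part of the potential, $\tilde\psi(\partial)$ is inverse Gaussian with parameter $\eta$, by reversal of paths. From $y\ne x$, the Markov chain moves to $y'$ with probability $\sW_{yy'}\tilde\psi(y')/(2\beta_y\tilde\psi(y))$. Hence excursions from $x$ that reach $\partial$ occur at rate $\frac12\eta\tilde\psi(\partial)$. Thus $\ell^2-1$ is exponential with this rate, and \eqref{eq:IG} gives \eqref{eq:localtime}.

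Next, write $\psi=\psi(x)$. By \eqref{eq:IG},
\[
\IP(\psi\ge2b\mid\eta)\le\E[\psi;\psi\ge2b\mid\eta]=\IP\big(\psi\le\tfrac1{2b}\mid\eta\big).
\]
If $(\psi-1)^2/\psi\ge2b$, then one of these two events occurs. Therefore
\[
\E[(\psi-b)_+\mid\eta]\ge\tfrac12\E[\psi;\psi\ge2b\mid\eta]\ge\tfrac14\IP(\mathcal N^2\ge2b\eta\mid\eta)\ge C_0^{-1}e^{-2b\eta}.
\]
With \eqref{eq:localtime}, this gives $\IP(\ell>3b)\le C_0\E(\psi-b)_+\le(3b)^{-p-1}$. By (F3), the same bound holds for every larger family of weights.

Stop the VRJP when $L_x$ reaches $(3b)^k$, if this happens before it hits $\partial$. It is then at $x$. Let $l_y\ge1$ be the value of $L_y$ at this moment, and from now on measure the time spent at $y$ in units of $l_y$. The jump rate from $y$ to $y'$ becomes $\sW_{yy'}l_yl_{y'}\cdot(L_{y'}/l_{y'})$. So the future is a new VRJP, with the larger weights $\sW_{yy'}l_yl_{y'}$ and with $L_y/l_y$ in place of $L_y$. By induction, $\IP(\ell>(3b)^k)\le(3b)^{-k(p+1)}$. We conclude from
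\[
\E\eta^{-p}=\frac1{\Gamma(p)}\int_0^\infty z^{p-1}\,\IP(\ell>1+z)\,\dd z.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:moments}
In regime (I), $\psi^\Lambda(x)^{\pm1}$ and $G^\Lambda(x,x)$ are bounded in every $L^p$, uniformly in $x$ and $\Lambda$. Lemma \ref{lem:mart} holds also for $\Lambda=\Z^d$, if $v$ is supported in a fixed finite set.
\end{proposition}

\begin{proof}
By \eqref{eq:IG}, $\E[\psi_n(0);\psi_n(0)>K]=\IP(\psi_n(0)<1/K)$. Since $\psi_n(0)\to\psi(0)>0$, this martingale is uniformly integrable (compare \cite{R22}). Hence $\E\psi(0)=1$ and $\psi^\Lambda=\E[\psi\mid\cF_\Lambda]$. Fix $p$. By the ergodic theorem there is a box $B\ni0$ with
\[
C_0\,\E\big(\avg_B\psi-1\big)_+\le3^{-2p-1}.
\]
By Jensen's inequality, the same holds for $\psi^\Lambda$, for every finite $\Lambda\supset B$. Identify $B$ to one vertex. By (F3) and Lemma \ref{lem:tail} with $b=1$, the parameter $\eta_B$ of this vertex satisfies $\E\eta_B^{-2p}\le C$, uniformly in $\Lambda$.

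By (F1), the identification does not change the law of $\beta_{\Lambda\setminus B}$. We may thus view $\eta_B$ in the original graph, as the total weight of paths from $B$ to $\Lambda^c$ with interior in $\Lambda\setminus B$. For each $y\in B$, fix a self-avoiding path in $B$ from $0$ to $y$. Concatenating paths shows that the parameter $\eta$ of the origin satisfies
\[
\eta\ge\eta_B\prod_{y\in B}\min\Big(1,\frac W{2\beta_y}\Big).
\]
The Cauchy--Schwarz inequality bounds $\E\eta^{-p}$ uniformly in $\Lambda$. The moment bounds follow from \eqref{eq:mom}, the identity $G^\Lambda(0,0)=\psi^\Lambda(0)/\eta$, monotonicity in $\Lambda$, and stationarity. They allow us to let $\Lambda\uparrow\Z^d$ in Lemma \ref{lem:mart}.
\end{proof}

\subsection{Green function estimates}

Given positive conductances $c$, put $\cE(v)=\sum_ec_e(\nabla_ev)^2$. Let $g_U$ be their Green function killed outside $U$, and let $g=g_\Lambda$. Then
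\begin{equation}\label{eq:var}
\|\mu\|_g^2:=\la\mu,g\mu\ra=\sup_v\big\{2\la\mu,v\ra-\cE(v)\big\}\le\sum_e\frac{\theta_e^2}{c_e}.
\end{equation}
Here $v$ ranges over functions with finite support in $\Lambda$, the sum is over edges meeting $\Lambda$, and $\theta$ is any vector field with $\nabla^*\theta=\mu$ in $\Lambda$. For the choice $c_{xy}=\psi^\Lambda(x)\psi^\Lambda(y)$, the equation $H\psi^\Lambda=0$ gives the factorization
\begin{equation}\label{eq:factor}
W\,G^U(x,y)=\psi^\Lambda(x)\psi^\Lambda(y)\,g_U(x,y),\qquad U\subset\Lambda.
\end{equation}

From now on, $q=2d/(d+1)$.

\begin{lemma}\label{lem:H-1}
Suppose that $1/c$ is bounded in every $L^p$. Let $n\ge1$, and assume $\Lambda\subset B_n$ if $d=2$. There are random variables $\mathcal M_n$, bounded in every $L^p$, such that for all $\mu$ supported in $B_n$ and all $\delta\in[1/n,1]$,
\[
n^{-(d+2)}\|\mu\|_g^2\le\mathcal M_n\big(\delta^{1/2}|\mu|_q^2+C_\delta[\mu]^2\big).
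\]
Here $|\mu|_q=(n^{-d}\sum|\mu|^q)^{1/q}$, and $[\mu]$ is the supremum of $n^{-d}|\sum_x\phi(x/n)\mu(x)|$ over $1$-Lipschitz $\phi$ with $|\phi|\le1$. In particular,
\begin{equation}\label{eq:apriori}
\|\mu\|_g^2\le C\mathcal M_n\,n^{d+2}|\mu|_q^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be the gradient of the fundamental solution of $-\Delta$ on $\Z^d$. It satisfies $|K(x)|\le C(1+|x|)^{1-d}$ and $|\nabla K(x)|\le C(1+|x|)^{-d}$. We use $\theta=K*\mu$ in \eqref{eq:var}. Split $K=K'+K''$ by a smooth cutoff, with $K'$ supported in $B_{2\delta n}$ and $K''=0$ in $B_{\delta n}$.

Let $1/k=1-\frac3{4d}$ and $1/r=\frac12-\frac1{4d}$. Then $\|K'\|_{\ell^k}\le C(\delta n)^{1/4}$. The inequalities of H\"older and Young give
\[
\sum_e\frac{(K'*\mu)_e^2}{c_e}\le\|K'*\mu\|_{\ell^r}^2\,\|c^{-1}\|_{\ell^{2d}(B_{4n})}
\le C\delta^{1/2}n^{d+2}|\mu|_q^2\cdot n^{-1/2}\|c^{-1}\|_{\ell^{2d}(B_{4n})}.
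\]
The last factor is bounded in every $L^p$. Next, $|K''(x)|+n|\nabla K''(x)|\le C_\delta(n+|x|)^{1-d}$, so $|K''*\mu(x)|\le C_\delta n^d(n+|x|)^{1-d}[\mu]$. It remains to note that $n^{d-2}\sum_e(n+|e|)^{2-2d}c_e^{-1}$ is bounded in every $L^p$. Here $|e|$ is the larger of the norms of the endpoints of $e$. For $d=2$ we use that the sum has only $O(n^2)$ terms.
\end{proof}

We next record regularity estimates for $c$-harmonic functions. For $d\ge3$, let $M_r(y)$ be one plus the average of $c_e^{2d}+c_e^{-2d}$ over the edges meeting $B_r(y)$. By \cite[Theorem 1.3 and Section 3]{ADS16}, there are $\kappa=\kappa(d)\geq2$ and an increasing function $\mathsf C$ such that, for $r\ge\kappa$, every positive function $v$ harmonic in $B_r(y)$ satisfies
\begin{equation}\label{eq:ADS}
v(y)\le\kappa M_r(y)^\kappa\avg_{B_r(y)}v,\qquad
\max_{B_{r/\kappa}(y)}v\le\mathsf C(M_r(y))\min_{B_{r/\kappa}(y)}v .
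\end{equation}

For $d=2$ an elementary estimate suffices. Put
\[
\Sigma(r,R)=\sum_{r\le|e|\le R}|e|^{-2}c_e^{-1},
\]
and let $S_\rho$ be the cycle $\{|x|=\rho\}$. Let $r\ge1$ and $R\ge4r$, and let $v$ be harmonic in $B_R$. By the maximum principle, $\osc_{B_r}v\le\sum_{e\subset S_\rho}|\nabla_ev|$ for each integer $\rho\in[r,R]$. Average with weights proportional to $1/\rho$ and apply Cauchy--Schwarz. This gives
\begin{equation}\label{eq:osc}
\big(\osc_{B_r}v\big)^2\le\frac{C\,\Sigma(r,R)}{\log^2(R/r)}\sum_{|e|\le R}c_e(\nabla_ev)^2 .
\end{equation}
For finite $U\subset\Lambda$, the orthogonal decomposition with respect to $\cE$ gives
\begin{equation}\label{eq:repro}
\la\mu,(g_\Lambda-g_U)\mu\ra=\sup\big\{\la\mu,v\ra^2:\ \cE(v)\le1,\ v=0\text{ off }\Lambda,\ v\text{ harmonic in }U\big\}.
\end{equation}

\begin{lemma}\label{lem:incr}
Let $r\ge1$ and $B_r(y)\subset U\subset\Lambda$, with $U$ finite. Put $X=\psi^\Lambda(y)-\psi^U(y)$.
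\begin{itemize}
\item[(a)] If $d\geq3$ and $W$ is as in regime (I), then $\|X\|_4^2\le Cr^{2-d}$, for $\Lambda$ finite or $\Lambda=\Z^d$.
\item[(b)] Let $d=2$, let $\Lambda$ be a box with $\dist(y,\Lambda^c)\le R$, and assume $\max_x\E\psi^\Lambda(x)^{100}\le A$. Then $\|X\|_4^2\le C_AW^{-1}(1+\log(R/r))$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $y=0$. Take $c_{xx'}=\psi^\Lambda(x)\psi^\Lambda(x')$ and put $Q=g_\Lambda-g_U$. By \eqref{eq:BDG} and \eqref{eq:factor},
\[
\|X\|_4^2\le CW^{-1}\|\psi^\Lambda(0)\|_8^2\,\|Q(0,0)\|_4 .
\]

(a) By the triangle inequality we may take $\Lambda=\Z^d$, and by Proposition \ref{prop:moments} we may take $r$ large. The kernel $Q$ is positive, harmonic in $B_r$ in each variable, and at most $g$. Applying \eqref{eq:ADS} twice, we get
\[
Q(0,0)\le CM_r(0)^{2\kappa}\,r^{-2d}\,\|\mathbf 1_{B_r}\|_g^2.
\]
By \eqref{eq:apriori}, $r^{d-2}Q(0,0)$ is bounded in every $L^p$.

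(b) Let $v$ be as in \eqref{eq:repro}. Choose integers $\rho\in[r/2,r]$ and $\rho'\in[R,2R]$ uniformly at random. Join $S_\rho$ to $S_{\rho'}$ by a lattice path that follows a uniformly chosen ray from the origin. The cycle $S_{\rho'}$ meets $\Lambda^c$, and $|v(0)|\le\max_{S_\rho}|v|$. So $|v(0)|$ is at most the sum of $|\nabla_ev|$ over the two cycles and the path. An edge $e$ is used with probability at most $C/|e|$. Averaging and applying Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:Qbound}
Q(0,0)\le C\,\Sigma(r/2,2R).
\end{equation}
By the identity in \eqref{eq:mom}, $\|c_e^{-1}\|_4\le C_A$, and the claim follows.
\end{proof}

\subsection{Homogenization and local limit theorem}

Let $D$ and $\Lambda$ be as in (I) or (II). In this subsection $c$ denotes random conductances, possibly depending on $N$, such that $c^{\pm1}$ is bounded in every $L^p$. We write $c(x)$ for the diagonal matrix with entries $c_{x,x+e_i}$.

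For a sequence $\xi=\xi_N$ of random fields and a constant $m$, we write $\xi\wto m$ if $\xi$ is bounded in $L^1$ and
\[
N^{-d}\sum_{x\in\Lambda}f_N(x)(\xi(x)-m)\to0\quad\text{in probability, for all }f\in C_c(\R^d).
\]
If $\xi\wto0$, then $[f_N\xi\mathbf 1_\Lambda]\to0$ in probability, by the Arzel\`a--Ascoli theorem. So Lemma \ref{lem:H-1}, with $n$ a fixed multiple of $N$, shows that
\begin{equation}\label{eq:average}
\xi\wto0,\ \ \xi\text{ bounded in }L^q\quad\Longrightarrow\quad N^{-(d+2)}\|f_N\xi\|_g^2\to0\text{ in probability.}
\end{equation}
If $\xi$ is bounded in every $L^p$, the convergence holds in every $L^p$, by \eqref{eq:apriori}.

For a vector-valued $\chi$, write $(\nabla\chi)_{ik}=\nabla_i\chi_k$. We say that \emph{condition $(\mathrm H_a)$} holds if for each $\e>0$ there are a vector field $\chi$ and a matrix field $\sJ$, possibly depending on $N$, with the following properties.
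\begin{itemize}
\item[(i)] We have $\sup_x\|\chi(x)\|_4=o(N)$. With $\sE=\Id+\nabla\chi$, we have $\sE^Tc\,\sE\wto m$ for a matrix $m\le(a+\e)\Id$.
\item[(ii)] The columns of $\sJ$ are divergence free, $\sJ$ is bounded in $L^q$, and $\sJ\wto\Id$. Also, $\sJ^Tc^{-1}\sJ\wto m'$ for a matrix $m'\le(a^{-1}+\e)\Id$.
\end{itemize}

\begin{proposition}\label{prop:hom}
Under $(\mathrm H_a)$, for every $f\in C_c^\infty(D)$,
\[
N^{-(d+2)}\|f_N\|_g^2\to a^{-1}\la f,\cG f\ra\quad\text{in every }L^p.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:apriori} it is enough to prove convergence in probability. All error terms below are meant in that sense.

(Lower bound.) For $\phi\in C_c^\infty(D)$, let $v(x)=N^2\phi(x/N)+N\chi(x)\cdot\nabla\phi(x/N)$. Then
\[
\nabla_iv(x)=N\big(\sE(x)\nabla\phi(x/N)\big)_i+O(1+|\chi(x+e_i)|).
\]
By \eqref{eq:var} and (i),
\[
N^{-(d+2)}\|f_N\|_g^2\ge2\int f\phi-(a+\e)\int|\nabla\phi|^2-o(1).
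\]
Now optimize over $\phi$ and let $\e\to0$.

(Upper bound.) Suppose first that $f=-\Delta\phi$ on $D$, with $\phi\in C_c^\infty(\R^d)$. Put $\theta(x)=N\sJ(x)\nabla\phi(x/N)$. Since the columns of $\sJ$ are divergence free, we have in $\Lambda$
\[
f_N(x)-\nabla^*\theta(x)=\sum_{i,k}\big(\sJ_{ik}(x-e_i)-\delta_{ik}\big)\partial_i\partial_k\phi(x/N)
+O\Big(N^{-1}\sum_i|\sJ(x-e_i)|\Big).
\]
By \eqref{eq:average} and \eqref{eq:apriori}, $\|f_N-\nabla^*\theta\|_g^2=o(N^{d+2})$. So \eqref{eq:var} and (ii) give
\[
N^{-(d+2)}\|f_N\|_g^2\le(a^{-1}+\e)\int_D|\nabla\phi|^2+o(1).
\]
For $d=2$, the function $\cG f$ extends smoothly across the boundary of the square by odd reflection. We can thus take $\phi=\cG f$ on $D$, which finishes the proof in this case.

For $d\ge3$, let $\phi^K$ be $\cG f$ multiplied by a smooth cutoff at radius $K$. Then $\int|\nabla\phi^K|^2\to\la f,\cG f\ra$ as $K\to\infty$. The function $f+\Delta\phi^K$ is $O(K^{-d})$ and is supported in $\{|x|\le2K\}$. By \eqref{eq:apriori},
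\[
\E\|(f+\Delta\phi^K)_N\|_g^2\le CK^{2-d}N^{d+2}.
\]
Use the triangle inequality and let $K\to\infty$.
\end{proof}

The next lemma is the classical construction of correctors.

\begin{lemma}\label{lem:H3}
In regime (I), the conductances $c_{xy}=\psi(x)\psi(y)$ satisfy $(\mathrm H_a)$, where $a\in(0,\infty)$ is given by \eqref{eq:defa}.
\end{lemma}

\begin{proof}
Stationary gradients have mean zero, so $(\E c_e^{-1})^{-1}\le a\le\E c_e$. Consider random vectors with the inner product $\E[V^Tc(0)V']$. Let $V_k$ be the projection of $e_k$ onto the orthogonal complement of the gradients of bounded stationary fields. By lattice symmetry, the Gram matrix of $V_1,\dots,V_d$ is $a\,\Id$. Each $V_k$ is a limit of vectors $e_k+\nabla\chi_k(0)$ with $\chi_k$ bounded and stationary. The ergodic theorem now gives (i).

Let $\sJ$ be the stationary field whose $k$th column at the origin is $a^{-1}c(0)V_k$. Orthogonality to gradients means that the columns are divergence free. It also gives $\E\sJ=\Id$ and $\E[\sJ^Tc^{-1}\sJ]=a^{-1}\Id$. Since $q<2$, H\"older's inequality shows $\sJ\in L^q$. The ergodic theorem gives (ii).
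\end{proof}

\begin{theorem}[Local limit theorem]\label{thm:LLT}
In regime (I), as $|x|\to\infty$,
\[
\frac{aW\,G^{\Z^d}(0,x)}{\cG(0,x)}-\psi(0)\psi(x)\to0\quad\text{in every }L^p.
\]
\end{theorem}

\begin{proof}
Let $N=|x|$. We may assume $x/N\to z$. By \eqref{eq:factor}, we must show that $N^{d-2}g(0,x)\to a^{-1}\cG(0,z)$ in every $L^p$. On $B_{N/4}\times B_{N/4}(x)$, the kernel $g$ is harmonic in each variable. As in Lemma \ref{lem:incr}(a), it follows that $N^{d-2}g(0,x)$ is bounded in every $L^p$.

For each fixed $\rho>0$, both $M_{\rho N}(0)$ and $M_{\rho N}(x)$ converge in probability to a constant that does not depend on $\rho$. Iterate the Harnack inequality in \eqref{eq:ADS} in each variable. We get constants $C,\gamma>0$ such that, for each small $\delta$ and with probability tending to one,
\[
\big|g(y,y')/g(0,x)-1\big|\le C\delta^\gamma\qquad\text{for all }y\in B_{\delta N},\ y'\in B_{\delta N}(x).
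\]
Apply the polarized form of Proposition \ref{prop:hom} to smooth probability densities supported within distance $\delta/2$ of $0$ and of $z$. Letting $\delta\to0$ gives convergence in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twopoint}]
By \eqref{eq:factor}, $\E[y_0y_x]=\E G^{\Z^d}(0,x)$. By Lemma \ref{lem:mart} with $U=\emptyset$, this equals $\mathrm{Cov}(\psi(0),\psi(x))$. Theorem \ref{thm:LLT} shows first that the covariance tends to zero. Hence $\E[\psi(0)\psi(x)]\to1$, and the same theorem gives the asymptotics.
\end{proof}

\section{Proof of Theorem \ref{thm:onepoint}}\label{sec:2d}

In this section $d=2$. For integers $L\geq1$, put $M(W,L)=\max_y\E\psi^{B_L}(y)^{100}$. We first work along a sequence of pairs $(W,L)$ that satisfies the a priori assumption
\begin{equation}\label{eq:assume}
W\to\infty,\qquad\log L\le2\pi W,\qquad M(W,L)\le A,
\end{equation}
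for some constant $A$. All radii may vary along the sequence. The proof has three steps, after which we remove the assumption.

\begin{lemma}[Step 1]\label{lem:step1}
Assume \eqref{eq:assume}. If $1\le R\le L$ and $-2\E\log\psi_R(0)\to\sigma^2$, then $\log\psi_R(0)\Rightarrow\sigma\mathcal N-\sigma^2/2$. Moreover, $(\psi^{B_L})^{\pm1}$ is bounded in every $L^p$.
\end{lemma}

\begin{lemma}[Step 2]\label{lem:step2}
Assume \eqref{eq:assume}. Suppose that $\liminf W^{-1}\log N>0$ and $-2\E\log\psi_N(0)\to\sigma^2$. Let $N'\in\{N,2N\}$, with $N'\le L$. Then, along a subsequence, the conductances $c_{xy}=\psi^{B_{N'}}(x)\psi^{B_{N'}}(y)$ satisfy $(\mathrm H_a)$ on $B_N$, with $a=e^{-\sigma^2}$.
\end{lemma}

\begin{lemma}[Step 3]\label{lem:step3}
Assume \eqref{eq:assume}. Uniformly in $1\le N\le L$,
\[
\frac1{\E\psi_N(0)^2}=1-\frac{\log N}{2\pi W}+o(1).
\]
\end{lemma}

For $y\in B_L$ and $R=\dist(y,B_L^c)$, Lemma \ref{lem:incr}(b) gives, under \eqref{eq:assume},
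\begin{equation}\label{eq:offcenter}
\|\psi^{B_L}(y)-\psi_R(y)\|_4^2\le C/W .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:onepoint}]
Fix $t_1<1$, and set $A=2\E Z_{t_1}^{100}$. We claim that
\begin{equation}\label{eq:boot}
M(W,L)<A\quad\text{for all large $W$ and all }L\le e^{2\pi t_1W}.
\end{equation}
Suppose this fails along a sequence. For fixed $L$, the function $M(\cdot,L)$ is continuous and tends to $1$ at infinity. This follows from the density \eqref{eq:model}, the inverse Gaussian law, \eqref{eq:mom} and \eqref{eq:crude}. By increasing $W$ we may therefore assume $M(W,L)=A$, so that \eqref{eq:assume} holds.

Let $y$ attain the maximum in $M(W,L)$, and let $R=\dist(y,B_L^c)$. Along a subsequence, $\log R/(2\pi W)\to t\in[0,t_1]$ and $\E\log\psi_R(0)$ converges. By \eqref{eq:offcenter} and Lemma \ref{lem:step1}, $\psi^{B_L}(y)$ converges with all its moments to a log-normal variable of mean one. By Lemma \ref{lem:step3}, this variable has the law of $Z_t$. Hence $A=\E Z_t^{100}\le A/2$, a contradiction. This proves \eqref{eq:boot}.

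For $t<1$, choose $t_1\in(t,1)$. Then \eqref{eq:boot} and Lemmas \ref{lem:step1} and \ref{lem:step3} prove the theorem. For $t\ge1$, the quantity $\E\sqrt{\psi_N(0)}$ is nonincreasing in $N$ at fixed $W$, by Jensen's inequality. So its upper limit is at most $\E\sqrt{Z_{t'}}=(1-t')^{1/8}$ for every $t'<1$, and it tends to zero.
\end{proof}

\subsection{Proof of Lemma \ref{lem:step1}}

Note that $\psi_1(0)\to1$ in every $L^p$. If $\log R=o(W)$, then Lemma \ref{lem:incr}(b) gives $\psi_R(0)\to1$ and $\sigma=0$. Passing to subsequences, we may thus assume $\liminf W^{-1}\log R>0$. Fix an integer $n$, and set
\[
R_j=R^{j/n}\quad(0\le j\le n),\qquad X_j(x)=\log\frac{\psi_{R_j}(x)}{\psi_{R_{j-1}}(x)}\quad(1\le j\le n).
\]
We omit the argument $x$ when it is $0$. For large $W$, Lemma \ref{lem:incr}(b) gives $\|\psi_{R_j}-\psi_{R_{j-1}}\|_4\le Cn^{-1/2}$. The moments of $\psi_{R_j}$ of orders $\pm28$ are bounded. So H\"older's inequality gives
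\begin{equation}\label{eq:small}
\|X_j\|_{7/2}\le Cn^{-1/2},\qquad \|e^{2|X_j|}\|_7\le C,\qquad \E\big[e^{2|X_j|}|X_j|^3\big]\le Cn^{-3/2},
\end{equation}
with $C$ independent of $n$. By the martingale property, $\E e^{X_j}=1$. Hence
\begin{equation}\label{eq:drift}
\E X_j=-\tfrac12\E X_j^2+O(n^{-3/2}).
\end{equation}

We claim that $X_j$ varies slowly at the scale $R_{j-1}$. More precisely, for fixed $k$ and $p$,
\begin{equation}\label{eq:slow}
\sup_{|x|\le W^kR_{j-1}}\|X_j(x)-X_j(0)\|_p\to0 .
\end{equation}
Let $r=W^{k+1}R_{j-1}$, which is $o(R_j)$, and let $v=\psi^{B_{R_j}}/\psi^{B_r}$. For the sites $x$ in \eqref{eq:slow}, Lemma \ref{lem:incr}(b) shows that both $\psi_{R_j}(x)$ and $\psi^{B_{R_j}}(x)$ are close to $\psi_{R_j/2}(x)$. It also shows that $\psi^{B_r}(x)$ is close to $\psi_{R_{j-1}}(x)$. The squared $L^4$ errors are $O(W^{-1}\log W)$. Thus $e^{X_j(x)}-v(x)\to0$ in probability, uniformly in $x$.

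The function $v$ is harmonic in $B_r$ for $c_{xy}=\psi^{B_r}(x)\psi^{B_r}(y)$. Let $\zeta$ be supported in $B_r$, equal to $1$ on $\{|x|\le r/2\}$, and such that $|\nabla\zeta|\le C/r$. Since $\cE(v,\zeta^2v)=0$, we have
\[
\sum_{|e|\le r/2}c_e(\nabla_ev)^2\le\cE(\zeta v)=\sum_{\{x,y\}}\psi^{B_{R_j}}(x)\psi^{B_{R_j}}(y)(\zeta(x)-\zeta(y))^2 .
\]
The right side is bounded in $L^1$. By \eqref{eq:osc}, $\E\osc_{B_{2r/W}}v\le C(\log W)^{-1/2}$. This proves \eqref{eq:slow} in probability, and the exponential moments in \eqref{eq:small} give it in $L^p$.

Slow variation implies asymptotic independence, in the following form. Let $Y,Y'$ be jointly stationary fields. Suppose that $Y(x)$ depends only on the potential in $B_\ell(x)$, where $\ell\ge1$, and that $Y'(x)-Y'(0)\to0$ in probability, uniformly in $|x|\le W\ell$. For bounded Lipschitz $\phi,\phi'$, stationarity and the law of large numbers give
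\begin{equation}\label{eq:indep}
\begin{split}
\E[\phi(Y(0))\phi'(Y'(0))]&=\E\Big[\phi'(Y'(0))\avg_{x\in B_{W\ell}}\phi(Y(x))\Big]+o(1)\\
&=\E\phi(Y(0))\;\E\phi'(Y'(0))+o(1).
\end{split}
\end{equation}
Apply this with $Y=(X_1,\dots,X_{j-1})$ and $Y'=X_j$, for each $j$. Together with \eqref{eq:small} and \eqref{eq:drift}, it yields
\[
\E e^{i\lambda\log\psi_R}=\prod_{j=1}^n\E e^{i\lambda X_j}+o(1)
=e^{-(i\lambda+\lambda^2)\sigma^2/2}+O(n^{-1/2})+o(1).
\]
Since $n$ is arbitrary, the first assertion follows.

Now take any sequence of sites $y\in B_L$. By \eqref{eq:offcenter}, every subsequence has a further subsequence along which $\psi^{B_L}(y)$ converges in law to a log-normal variable $Z'$, possibly constant. By \eqref{eq:assume}, $\E(\psi^{B_L}(y)-b)_+\to\E(Z'-b)_+$. The limit decays faster than any power of $b$. So, for each $p$, the hypothesis of Lemma \ref{lem:tail} eventually holds with some fixed $b$. With \eqref{eq:mom}, this proves the second assertion.\qed

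\subsection{Proof of Lemma \ref{lem:step2}}

The lemma says that the effective conductivity is the geometric mean of the conductances, as in Dykhne's formula \cite{D71}. We build approximate correctors one block of scales at a time. A construction of this kind is used in \cite{CMOW22} for a diffusion with random drift.

Take $R=N/W^2$, and keep the notation $n,R_j,X_j$. By Lemma \ref{lem:incr}(b), $-2\E\log\psi_R\to\sigma^2$. The same lemma, \eqref{eq:slow} and Lemma \ref{lem:step1} show that
\begin{equation}\label{eq:capprox}
c(x)^{\pm1}-\psi_R(x)^{\pm2}\,\Id\to0\quad\text{in every $L^p$, uniformly over all but $o(N^2)$ sites of }B_N .
\end{equation}
Fix a sign $\pm$.

\medskip
(One block.) Let $\xi_j$ be $X_j$ truncated to $[-1,1]$, and put $\ell=W^4R_{j-1}$ and $\ell'=WR_j$. Let $\rho$ be a smooth radial probability density on the unit disc, and let $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$. Let $\Gamma$ be the radial solution of $\Delta\Gamma=\rho_\ell-\rho_{\ell'}$ on $\R^2$ that vanishes outside the disc of radius $\ell'$. Its derivatives of order $k\ge1$ are $O((\ell+|x|)^{-k})$. Using convolution on $\Z^2$, define
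\[
w=\Gamma*\xi_j,\qquad \varphi_j=\pm2(\nabla_1^*w,\nabla_2^*w),\qquad A_j=\nabla\varphi_j .
\]
These fields are stationary and depend on the potential within distance $2WR_j$. Summing the bounds on the derivatives of $\Gamma$ gives
\begin{equation}\label{eq:phibounds}
|\varphi_j|\le CWR_j,\qquad|\nabla A_j|\le C/(W^4R_{j-1}).
\end{equation}
The lattice Laplacian of $\Gamma$ differs from $\rho_\ell-\rho_{\ell'}$ by $o(1)$ in $\ell^1(\Z^2)$. By \eqref{eq:slow} and the law of large numbers, it follows that $\Delta w-(\xi_j-\E\xi_j)\to0$ in every $L^p$. Also, $\|\Delta w\|_p\le C\|\xi_j\|_p$. With $|A|^2=\tr A^TA$, we have
\begin{equation}\label{eq:Aid}
\tr A_j=\mp2\Delta w,\qquad \E|A_j|^2=4\E(\Delta w)^2,\qquad \|A_j\|_p\le C_p\|\xi_j\|_p\quad(1<p<\infty).
\end{equation}
The second identity is summation by parts under the expectation. The third statement comes from the discrete Calder\'on--Zygmund inequality $\|\nabla_i\nabla_k^*v\|_{\ell^p}\le C_p\|\Delta v\|_{\ell^p}$. Apply it to $v=w\mathbf 1_{B_m}$, take the expectation of the $p$th powers, divide by $|B_m|$, and let $m\to\infty$.

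Pass to a subsequence along which $(X_j,A_j)_{j\le n}$ converges in law. By \eqref{eq:slow}, \eqref{eq:phibounds} and \eqref{eq:indep}, the $n$ limiting pairs are independent. A symmetry $O$ of $\Z^2$ fixing the origin transforms $A_j$ into $OA_jO^T$, up to bounded shifts of the argument. These shifts are negligible by \eqref{eq:phibounds}. Hence the limit of
\[
\E\big[e^{\pm2X_j}(\Id+A_j)^T(\Id+A_j)\big]
\]
commutes with all such $O$, and so it equals $\lambda_j\Id$ for a scalar $\lambda_j$. Take half the trace and expand the exponential. With $v_j=\lim\E X_j^2$, the estimates \eqref{eq:small}, \eqref{eq:drift} and \eqref{eq:Aid} give
\begin{equation}\label{eq:lambda}
\begin{split}
\lambda_j&=\lim\E\big[e^{\pm2X_j}\big(1+\tr A_j+\tfrac12|A_j|^2\big)\big]\\
&=(1\pm2\lim\E X_j+2v_j)-4v_j+2v_j+O(n^{-3/2})\\
&=1\pm2\lim\E X_j+O(n^{-3/2}).
\end{split}
\end{equation}
The truncation contributes only to the error term, since $|X_j||X_j-\xi_j|\le|X_j|^3$.

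\medskip
(All blocks.) Put $\chi^0=0$ and $\chi^j=\varphi_j+(\Id+A_j)^T\chi^{j-1}$. By induction, $\|\chi^j\|_p\le C_{p,n}WR_j$ for all $p$. By the product rule and \eqref{eq:phibounds},
\[
\Id+\nabla\chi^j=(\Id+\nabla\chi^{j-1})(\Id+A_j)+O(W^{-3})\quad\text{in every }L^p.
\]
Let $\chi^\pm=\chi^n$ and $\sE^\pm=\Id+\nabla\chi^\pm$. Then
\[
\sE^\pm=(\Id+A_1)\cdots(\Id+A_n)+o(1),\qquad \psi_R=e^{X_1+\dots+X_n}+o(1),
\]
and both are bounded in every $L^p$. In the limit we integrate out the independent pairs in the order $j=1,\dots,n$. By \eqref{eq:lambda},
\begin{equation}\label{eq:dykhne}
\lim\E\big[\psi_R^{\pm2}(\sE^\pm)^T\sE^\pm\big]=\lambda_1\cdots\lambda_n\,\Id=\big(e^{\mp\sigma^2}+O(n^{-1/2})\big)\Id .
\end{equation}

The fields $\psi_R$ and $\chi^\pm$ are stationary, with range of dependence $O(WR)=o(N)$, and $\|\chi^\pm\|_4=o(N)$. For large $n$, the law of large numbers, \eqref{eq:capprox} and \eqref{eq:dykhne} give (i) with $\chi=\chi^+$.

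For (ii) we use planar duality. For $p\in\R^2$, set
\[
\Theta(x)=(-p_2,p_1)\cdot(x+\chi^-(x)),\qquad
\sJ(x)p=\big(\nabla_2\Theta(x-e_2),\,-\nabla_1\Theta(x-e_1)\big).
\]
This field is stationary and divergence free, with mean $p$. By \eqref{eq:phibounds}, $|\sJ p|^2=|\sE^-(-p_2,p_1)^T|^2+o(1)$ in every Lebesgue space, where the norms are Euclidean. So \eqref{eq:capprox} and \eqref{eq:dykhne}, with the minus sign, give (ii) for large $n$. A diagonal subsequence works for all $n$.\qed

\subsection{Proof of Lemma \ref{lem:step3}}

Put $m(N)=\E\psi_N(0)^2\geq1$. For $2N\le L$, use the conductances $c_{xy}=\psi^{B_{2N}}(x)\psi^{B_{2N}}(y)$, and let $Q=g_{B_{2N}}-g_{B_N}$. By \eqref{eq:BDG} and \eqref{eq:factor},
\begin{equation}\label{eq:mrec}
m(2N)-m(N)=W^{-1}\E\big[\psi_{2N}(0)^2\,Q(0,0)\big].
\end{equation}
By \eqref{eq:Qbound} and Lemma \ref{lem:step1}, $Q(0,0)$ is bounded in every $L^p$. So the right side of \eqref{eq:mrec} is always $O(1/W)$.

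Take a sequence with $\liminf W^{-1}\log N>0$. Pass to a subsequence along which $-2\E\log\psi_N(0)\to\sigma^2$ and the conclusion of Lemma \ref{lem:step2} holds on both $B_N$ and $B_{2N}$. Let $f$ be a smooth probability density supported in $(-\delta,\delta)^2$, and let $\mu=f_N/\sum f_N$. Proposition \ref{prop:hom} gives
\[
\la\mu,Q\mu\ra\to e^{\sigma^2}\la f,(\cG_{2D}-\cG)f\ra ,
\]
where $\cG_{2D}(z,z')=\cG(z/2,z'/2)$. The kernel $\cG_{2D}-\cG$ is continuous at $(0,0)$, with value $\frac{\log2}{2\pi}$. By \eqref{eq:repro} and \eqref{eq:osc},
\[
\E\la\mu-\delta_0,Q(\mu-\delta_0)\ra\le C/\log(1/\delta).
\]
Since $Q$ is positive semidefinite, we can let $\delta\to0$ and obtain the local limit theorem
\[
Q(0,0)\to e^{\sigma^2}\frac{\log2}{2\pi}\quad\text{in probability.}
\]
By Lemma \ref{lem:step1}, both $m(N)$ and $m(2N)$ tend to $e^{\sigma^2}$. Dividing \eqref{eq:mrec} by their product gives
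\[
\frac1{m(N)}-\frac1{m(2N)}=\frac{\log2+o(1)}{2\pi W}.
\]
The constant does not depend on the subsequence. So this holds uniformly for $e^{\e W}\le N\le L/2$, for each $\e>0$. Sum over dyadic $N$. The scales below $e^{\e W}$ contribute $O(\e)$, and $m(1)\to1$. Non-dyadic radii are handled by Lemma \ref{lem:incr}(b).\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We treat the two regimes together. Let $\psi=\psi^\Lambda$ and $c_{xy}=\psi(x)\psi(y)$. We have the following four facts.
\begin{itemize}
\item[(A)] The fields $\psi^{\pm1}$ are bounded in every $L^p$.
\item[(B)] If $r\geq1$, and $B_r(y)\subset U\subset B_{10r}(y)\cap\Lambda$ with $U$ a box, then $\|\psi^U(y)-\psi_r(y)\|_4^2\le CW^{-1}r^{2-d}$.
\item[(C)] If $\phi$ is continuous and $|\phi(z)|\le C(z^p+z^{-p})$, then $\phi(\psi)\wto\E\phi(Z)$.
\item[(D)] For $f\in C_c^\infty(D)$, $N^{-(d+2)}\|f_N\|_g^2\to a^{-1}\la f,\cG f\ra$ in every $L^p$.
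\end{itemize}
In regime (I), these follow from Proposition \ref{prop:moments}, Lemma \ref{lem:incr}(a), the ergodic theorem, and Lemma \ref{lem:H3} with Proposition \ref{prop:hom}.

In regime (II), \eqref{eq:boot} shows that \eqref{eq:assume} holds with $L=N$. So (A) and (B) follow from Lemmas \ref{lem:step1} and \ref{lem:incr}(b). For (C), replace $\psi$ by $\psi_{N/W}$ using Lemma \ref{lem:incr}(b), and apply the law of large numbers and Theorem \ref{thm:onepoint}. For (D), apply Lemma \ref{lem:step2} and Proposition \ref{prop:hom} along subsequences, with $e^{-\sigma_t^2}=1-t$.

Write $\mathrm{id}(z)=z$. The proof rests on two propositions.

\begin{proposition}\label{prop:linear}
Theorem \ref{thm:main} holds for $F=\mathrm{id}$.
\end{proposition}

\begin{proposition}\label{prop:replace}
For $F\in\mathfrak F$ and $f\in C_c^\infty(D)$, we have $\cX_N(F,f)-I_F\,\cX_N(\mathrm{id},f)\to0$ in $L^1$.
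\end{proposition}

Since $I_{\mathrm{id}}=\E Z=1$, together they imply Theorem \ref{thm:main}.

\subsection{Proof of Proposition \ref{prop:linear}}

Apply Lemma \ref{lem:mart} with $U=\emptyset$ and $v=\alpha_Nf_N$. Then $X=\cX_N(\mathrm{id},f)$, and $V=N^{-(d+2)}\|f_N\psi\|_g^2$ by \eqref{eq:factor}. By (C) and \eqref{eq:average}, we may replace $f_N\psi$ by $f_N$ in this expression. So (D) gives $V\to V_\infty:=a^{-1}\la f,\cG f\ra$ in every $L^p$.

By \eqref{eq:BDG}, $X$ is bounded in every $L^p$. Every limit law of $X$ therefore satisfies $\E P_k(X,V_\infty)=0$ for all $k\ge1$. These identities determine the moments recursively, and they are those of the centered Gaussian law with variance $V_\infty$.

Given $\psi$, the variable $\cS_N(f')$ is centered Gaussian with variance $N^{-(d+2)}\|f'_N\|_g^2$. By (D),
\[
\E\big[e^{i\cS_N(f')}\mid\psi\big]\to e^{-\la f',\cG f'\ra/(2a)}\quad\text{in probability.}
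\]
This identifies the joint characteristic function in the limit. Linearity in $f$ and $f'$ gives the joint convergence for several test functions.\qed

\subsection{Proof of Proposition \ref{prop:replace}}

Replacing $F$ by $F-I_F\,\mathrm{id}$, we may assume $I_F=0$. Fix $\e>0$ small enough that the $10\e$-neighbourhood of $\operatorname{supp}f$ lies in $D$. Using a finite smooth partition of unity, write $f=\sum_if^i$, where $\sum_i|f^i|=|f|$ and $f^i$ is supported within distance $\e$ of a point $z_i\in\operatorname{supp}f$. Put $U_i=B_{3\e N}(\lfloor Nz_i\rfloor)$, and let $r\in(\e N/2,\e N]$ be a power of two. For large $N$, if $f^i_N(x)\neq0$, then $B_r(x)\subset U_i\subset B_{10r}(x)\subset\Lambda$. For these $x$, Lemma \ref{lem:incr} gives
\begin{equation}\label{eq:late}
\|\psi(x)-\psi^{U_i}(x)\|_4^2\le C_\e W^{-1}N^{2-d}.
\end{equation}
The right side tends to zero in both regimes. By Taylor's formula,
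\[
\sum_xf_N(x)F(\psi(x))=\mathsf A+\sum_i\mathsf M_i+\mathsf R,
\]
where $\mathsf R$ is the second-order remainder and
\[
\mathsf A=\sum_{i,x}f^i_N(x)F(\psi^{U_i}(x)),\qquad
\mathsf M_i=\big\la f^i_NF'(\psi^{U_i}),\ \psi-\psi^{U_i}\big\ra.
\]
In the It\^o decomposition of \cite{NN23}, the terms $\mathsf A$, $\mathsf M_i$ and $\mathsf R$ correspond to the early part, the late martingale and the late It\^o correction.

\medskip
(Step 1: the early part.) We telescope over dyadic radii:
\begin{align*}
\mathsf A=\sum_xf_N(x)F(\psi_1(x))&+\sum_{\rho=1,2,4,\dots,r/2}\ \sum_xf_N(x)\big(F(\psi_{2\rho}(x))-F(\psi_\rho(x))\big)\\
&+\sum_x\sum_if^i_N(x)\big(F(\psi^{U_i}(x))-F(\psi_r(x))\big).
\end{align*}
Assign the scale $\rho=1$ to the first sum and $\rho=r$ to the last one. In a sum of scale $\rho$, the terms indexed by $x$ have range of dependence $O(\rho)$. By (A) and (B), each has variance at most $CW^{-1}\rho^{2-d}$, with $C$ independent of $\e$. For the first sum we use instead $\|\psi_1-1\|_4^2\le C/W$, which follows from the inverse Gaussian law. After multiplication by $\alpha_N$, a sum of scale $\rho$ thus has variance at most
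\[
C\alpha_N^2\,N^d\rho^d\,W^{-1}\rho^{2-d}=C(\rho/N)^2 .
\]
Adding the standard deviations, we get $\alpha_N\|\mathsf A-\E\mathsf A\|_2\le C\e$.

\medskip
(Step 2: the martingale part.) The vector $f^i_NF'(\psi^{U_i})$ is $\cF_{U_i}$-measurable. By Lemma \ref{lem:mart} and \eqref{eq:factor}, we have $\E\mathsf M_i=0$ and
\[
\alpha_N^2\,\E\mathsf M_i^2\le N^{-(d+2)}\,\E\big\|f^i_N\,\psi F'(\psi^{U_i})\big\|_g^2 .
\]
By \eqref{eq:late} and (A), $\psi\,(F'(\psi^{U_i})-F'(\psi))$ tends to zero in every $L^p$, uniformly on the support of $f^i_N$. By \eqref{eq:apriori}, we may therefore replace $F'(\psi^{U_i})$ by $F'(\psi)$. Now (C) gives $\psi F'(\psi)\wto I_F=0$. By \eqref{eq:average}, $\alpha_N\mathsf M_i\to0$ in $L^2$ for each $i$.

\medskip
(Step 3: the remainder.) By (A), \eqref{eq:late} and the growth condition on $F''$,
\[
\alpha_N\,\E|\mathsf R|\le C_\e\,\alpha_NN^d\,W^{-1}N^{2-d}=C_\e\,W^{-1/2}N^{-(d-2)/2}\to0 .
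\]

Together, the three steps give $\limsup_N\E|\cX_N(F,f)|\le C\e$. Since $\e$ is arbitrary, the proposition follows.\qed

\subsection{Proof of Corollary \ref{cor:vrjp}}

By \cite[Theorem 1(iii)]{SZ19}, we may take $e^{u^0_x}$ proportional to $G^{\Z^d}(0,x)+\psi(0)\psi(x)/(2\gamma)$, where $\gamma$ is an independent Gamma variable with parameter $1/2$. By \eqref{eq:factor},
\[
u^0_x=\mathrm{const}+\log\psi(x)+\log\big(1+2\gamma\,g(0,x)/W\big).
\]
Since $f$ is smooth and $\int f=0$, we have $\sum_xf_N(x)\to0$. So neither the random constant nor the centering contributes to the limit. The proof of Theorem \ref{thm:LLT} gives $\E g(0,x)\le C(1+|x|)^{2-d}$. The last term therefore contributes $O(\alpha_NN^2)=o(1)$ in $L^1$. We conclude by Theorem \ref{thm:main} with $F=\log$.\qed

\begin{thebibliography}{CMOW22}

\bibitem[AALR79]{AALR79} E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Scaling theory of localization: absence of quantum diffusion in two dimensions, \emph{Phys. Rev. Lett.} 42 (1979), 673--676.

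\bibitem[ADS16]{ADS16} S. Andres, J.-D. Deuschel and M. Slowik, Harnack inequalities on weighted graphs and some applications to the random conductance model, \emph{Probab. Theory Related Fields} 164 (2016), 931--977.

\bibitem[BH22]{BH22} R. Bauerschmidt and T. Helmuth, Spin systems with hyperbolic symmetry: a survey, \emph{Proc. Int. Cong. Math. 2022}, Vol. 5, 3986--4008.

\bibitem[BLPS25]{BLPS25} Q. Berger, A. Legrand, R. Poudevigne and C. Sabot, A random polymer approach to the weak disorder phase of the vertex reinforced jump process, preprint (2025).

\bibitem[CMOW22]{CMOW22} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang, The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off, preprint (2022).

\bibitem[CNN22]{CNN22} C. Cosco, S. Nakajima and M. Nakashima, Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$, \emph{Stochastic Process. Appl.} 151 (2022); arXiv:2005.12689.

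\bibitem[CSZ17]{CSZ17} F. Caravenna, R. Sun and N. Zygouras, Universality in marginally relevant disordered systems, \emph{Ann. Appl. Probab.} 27 (2017), 3050--3112.

\bibitem[CSZ20]{CSZ20} F. Caravenna, R. Sun and N. Zygouras, The two-dimensional KPZ equation in the entire subcritical regime, \emph{Ann. Probab.} 48 (2020), 1086--1127.

\bibitem[D71]{D71} A. M. Dykhne, Conductivity of a two-dimensional two-phase system, \emph{Soviet Phys. JETP} 32 (1971), 63--65.

\bibitem[DMR17]{DMR17} M. Disertori, F. Merkl and S. W. W. Rolles, A supersymmetric approach to martingales related to the vertex-reinforced jump process, \emph{ALEA} 14 (2017), 529--555.

\bibitem[DS10]{DS10} M. Disertori and T. Spencer, Anderson localization for a supersymmetric sigma model, \emph{Comm. Math. Phys.} 300 (2010), 659--671.

\bibitem[DSZ10]{DSZ10} M. Disertori, T. Spencer and M. R. Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, \emph{Comm. Math. Phys.} 300 (2010), 435--486.

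\bibitem[G20]{G20} T. Gerard, Representations of the vertex reinforced jump process as a mixture of Markov processes on $\Z^d$ and infinite trees, \emph{Electron. J. Probab.} 25 (2020).

\bibitem[J22]{J22} S. Junk, New characterization of the weak disorder phase of directed polymers in bounded random environments, \emph{Comm. Math. Phys.} 389 (2022), 1087--1097.

\bibitem[KP21]{KP21} G. Kozma and R. Peled, Power-law decay of weights and recurrence of the two-dimensional VRJP, \emph{Electron. J. Probab.} 26 (2021); arXiv:1911.08579.

\bibitem[LW20]{LW20} G. Letac and J. Weso\l owski, Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral, \emph{J. Multivariate Anal.} 175 (2020).

\bibitem[NN23]{NN23} S. Nakajima and M. Nakashima, Fluctuations of two-dimensional stochastic heat equation and KPZ equation in subcritical regime for general initial conditions, \emph{Electron. J. Probab.} 28 (2023).

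\bibitem[NS97]{NS97} A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997), 55--84.

\bibitem[P24]{P24} R. Poudevigne-Auboiron, Monotonicity and phase transition for the VRJP and the ERRW, \emph{J. Eur. Math. Soc.} 26 (2024). Theorem numbers refer to arXiv:1911.02181.

\bibitem[R22]{R22} V. Rapenne, About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\Z^d$, preprint (2022).

\bibitem[S21]{S21} C. Sabot, Polynomial localization of the 2D-vertex reinforced jump process, \emph{Electron. Commun. Probab.} 26 (2021); arXiv:1907.07949.

\bibitem[ST15]{ST15} C. Sabot and P. Tarr\`es, Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model, \emph{J. Eur. Math. Soc.} 17 (2015), 2353--2378.

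\bibitem[STZ17]{STZ17} C. Sabot, P. Tarr\`es and X. Zeng, The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs, \emph{Ann. Probab.} 45 (2017), 3967--3986.

\bibitem[SZ19]{SZ19} C. Sabot and X. Zeng, A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs, \emph{J. Amer. Math. Soc.} 32 (2019), 311--349; arXiv:1507.07944.

\bibitem[Z91]{Z91} M. R. Zirnbauer, Fourier analysis on a hyperbolic supermanifold with constant curvature, \emph{Comm. Math. Phys.} 141 (1991), 503--522.

\end{thebibliography}
\end{document}
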